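\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\e}{{\rm e}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm d}

\begin{document}
\title{The local-global principle for thin multiplicative sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a linear equation in three or more integers, all composed of primes from an arbitrary set of $Z^{1-\theta}$ primes up to $Z$, obeys the local-global principle, provided that $\theta$ is small and the coefficients are at most $\exp(Z^\theta)$. This is a case of Skolem's conjecture. For well-distributed sets of primes we obtain an asymptotic formula for the number of solutions of $a+b=c$, in multiplicative sets with as few as $x^{4/5}$ elements up to $x$.
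\end{abstract}
\maketitle

\section{Introduction}
Let $\cP$ be a set of primes, let $\cS=\cS(\cP)$ be the set of positive integers composed of primes from $\cP$, and let $S(x)$ count the elements of $\cS$ up to $x$. To solve linear equations in $\cS$ one studies
\[
R_f(\alpha,x):=\sum_{n\leq x}f(n)\e(n\alpha),
\]
where $\e(t)=\e^{2i\pi t}$, and $f$ is supported on $\cS$ and belongs to the class $\mathcal M$ of completely multiplicative functions bounded by $1$. La Bret\`eche and Granville \cite{BG} described the large values of these sums and deduced the local-global formula
\[
\#\{a,b,c\in\cS:\ a+b=c\leq x\}=\frac{S(x)^3}{2x}\prod_{p\notin\cP}\Big(1-\frac1{(p-1)^2}\Big)+o(x^2).
\]
This is informative only if $\cS$ has positive density. Matthiesen \cite{Ma} treats densities as small as a power of $1/\log x$, under regularity hypotheses. The optimal pointwise bound for general $f$ is now known \cite{Go,Ro}, but it saves at most a factor $\log x$.

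Our aim is to establish a local-global principle when $\cS$ is sparse by a \emph{power}. We call a tuple of integers \emph{primitive} if its greatest common divisor is $1$.

\begin{thm}\label{thm1}
For each integer $s\geq3$ there exists $\theta=\theta(s)>0$ such that the following holds for all sufficiently large $Z$. Let $\cP$ be any set of at least $Z^{1-\theta}$ primes $\leq Z$, and let $\ell_1,\dots,\ell_s$ be non-zero integers, not all of the same sign, with $|\ell_i|\leq\exp(Z^\theta)$. Then the equation
\begin{equation}\label{eq}
\ell_1n_1+\dots+\ell_sn_s=0
\end{equation}
has a primitive solution in $\cS$ if and only if, for every $m\geq1$, the corresponding congruence modulo $m$ has a primitive solution in $\cS$. In that case \eqref{eq} has at least $\exp(Z^{1/20})$ primitive solutions in $\cS$.
\end{thm}

Nothing is assumed about the distribution of $\cP$. Its elements might all be $1\pmod q$ with $q$ a small power of $Z$, or all be quadratic residues modulo a prime far larger than $Z$, or all have $p^{it}$ close to $1$.

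Equation \eqref{eq} is the general linear $S$-unit equation over $\mathbb Q$. Skolem \cite{Sk} conjectured that such exponential equations obey the local-global principle. This is known for groups of rank one \cite{BBL} and for special families of equations (see \cite{BH}). Theorem \ref{thm1} proves it, with all moduli allowed, for every sufficiently dense set of primes. The full conjecture restricts neither $\cP$ nor the coefficients, and we do not prove that. Our $\theta$ is small, and the proof uses the recent zero-free half-plane for Dirichlet $L$-functions \cite{OAI}.

Applying Theorem \ref{thm1} to $\cP\cap[2,Z]$ gives the following for infinite $\cP$.

\begin{cor}\label{cor1}
Suppose that $\cP$ contains at least $Z^{1-\theta(s)}$ primes $\leq Z$, for arbitrarily large $Z$. If \eqref{eq} has one solution in $\cS$ then it has infinitely many primitive solutions in $\cS$. In particular, when $s=3$, the set $\cS$ contains infinitely many primitive three-term arithmetic progressions, and $a+b=c$ has infinitely many primitive solutions in $\cS$ if and only if $2\in\cP$.
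\end{cor}

Under a mild hypothesis on $\cP$ we can count the solutions, in much thinner sets and without using \cite{OAI}. Call $\cP$ \emph{$\kappa$-thick} if, for all fixed coprime $a,q$ and fixed $\lambda>1$, the interval $(T,\lambda T]$ contains at least $T^\kappa$ primes $p\in\cP$ with $p\equiv a\pmod q$, once $T$ is large. Let $\cS_y=\cS(\cP\cap[2,y])$, with counting function $S_y$, and define $\sigma=\sigma(x,y)$ by
\begin{equation}\label{saddle}
\sum_{p\in\cP,\ p\leq y}\frac{\log p}{p^\sigma-1}=\log x .
\end{equation}
With $c_q$ denoting Ramanujan's sum, let
\[
g(q):=\frac1{\phi(q)}\sum_{d|q,\ d\in\cS}\mu(q/d)d^{1-\sigma}\quad\text{and}\quad \mathfrak S(N):=\sum_{q\geq1}g(q)^3c_q(N).
\]
Throughout, $\sigma_*:=(1+\sqrt{73})/12=.7953\ldots$

\begin{thm}\label{thm2}
Let $\cP$ be $\kappa$-thick, and let $x\to\infty$ with $\sigma(x,y)$ in a compact subinterval of $(\sigma_*,\kappa)$. Then
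\[
\#\{a,b,c\in\cS_y:\ a+b=c\leq x\}=\Big(\frac{\sigma^3\Gamma(\sigma)^2}{(3\sigma-1)\Gamma(2\sigma)}\mathfrak S(0)+o(1)\Big)\frac{S_y(x)^3}x .
\]
For primitive solutions the main term is multiplied by $\prod_{p\in\cP}(1-p^{1-3\sigma})$. If $x=N$ is an integer then
\[
\#\{a,b,c\in\cS_y:\ a+b+c=N\}=\Big(\frac{\Gamma(1+\sigma)^3}{\Gamma(3\sigma)}\mathfrak S(N)+o(1)\Big)\frac{S_y(N)^3}N .
\]
For every integer $N\geq0$ we have $\mathfrak S(N)\asymp1$, unless $N$ is even and $2\notin\cP$.
\end{thm}

For fixed $\sigma<\kappa$ the sum in \eqref{saddle} tends to infinity with $y$ in bounded steps, so every large $x$ has an admissible $y$. Hence if $\cP$ is $\frac45$-thick then every large odd integer is a sum of three elements of $\cS$. The set of all primes is $\kappa$-thick for every $\kappa<1$, and then $\sigma(x,(\log x)^K)\to1-1/K$.

\begin{cor}\label{cor2}
Let $K>(11+\sqrt{73})/4=4.886\ldots$ There are $x^{2-3/K+o(1)}$ primitive solutions of $a+b=c\leq x$ in which no prime factor of $abc$ exceeds $(\log x)^K$. Every large $N$ is a sum of three positive integers with no prime factor exceeding $(\log N)^K$.
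\end{cor}

The $xyz$ conjecture of Lagarias and Soundararajan \cite{LS} predicts infinitely many such solutions for every $K>\frac32$. They obtained $K>8$ on the Generalized Riemann Hypothesis. Following work of La Bret\`eche and Granville and of Drappeau, Harper \cite{Ha} obtained an unspecified large $K$ unconditionally.

Both theorems rest on the mean value estimate stated next, which is proved in sections 2 to 5. We deduce Theorem \ref{thm2} in section 6. In section 7 we find the characters that can obstruct \eqref{eq} and prove Theorem \ref{thm1}.

\subsection{Mean values of $R_f(\alpha,x)$ on the minor arcs}
Define the \emph{height} of $\alpha$ to be
\[
h_x(\alpha):=\min_{q\geq1}\max\{q,\,x\|q\alpha\|\},
\]
where $\|\cdot\|$ is the distance to the nearest integer.

\begin{thm}\label{thm3}
Fix $1/\sqrt2<\sigma_0<1$ and a real number $s>s_0:=4\sigma_0/((2\sigma_0-1)(1+\sigma_0))$. There exist $\eta\in(0,1)$ and $k\geq1$ with the following property. Let $\cP$ be a set of primes $\leq y$, and suppose that $S(t)\leq Dt^\sigma$ for all $t>0$, where $\sigma_0\leq\sigma\leq1$. If $f\in\mathcal M$ is supported on $\cS$, $x\geq1$ and $R\geq y^k$, then
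\begin{equation}\label{minor}
\int_{h_x(\alpha)\geq R}|R_f(\alpha,x)|^s\,\d\alpha\ll\frac{(Dx^\sigma)^s}{xR^{\eta}},
\end{equation}
the integral being over $\mathbb R/\mathbb Z$. If moreover $S(t)\gg t^\kappa$ for $1\leq t\leq y$, where $\kappa-\sigma$ is at least a positive constant, then \eqref{minor} holds for all $R\geq1$.
\end{thm}

We have $s_0<3$ exactly when $\sigma_0>\sigma_*$. Harper \cite{Ha} bounded the $s$th moment over friable numbers, with arbitrary bounded coefficients, for $s>2+C(1-\sigma)$ with $C$ unspecified. From him we take the plan of combining a fractional moment with a weak pointwise bound. Parseval's identity and the classical bilinear estimate cannot handle $s=3$ below $\sigma=\frac56$. We pass that point by showing that the large values of $R_f$, if numerous, are covered by few denominators.

\section{Known results on well-spaced points}
We write $\eps$ for an arbitrarily small positive number, not always the same, and use the divisor bound without comment. Let $\widehat w(\alpha)=\sum_nw(n)\e(n\alpha)$, and let $*$ be Dirichlet convolution. For $X\geq1$, a subset of $\mathbb R/\mathbb Z$ is \emph{$X$-spaced} if its points are at least $1/X$ apart. If $E$ is $X$-spaced then the large sieve gives
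\begin{equation}\label{LS}
\sum_{\alpha\in E}\Big|\sum_{|n|\ll X}a_n\e(n\alpha)\Big|^2\ll X\sum_n|a_n|^2,\qquad
\sum_{|n|\ll X}\Big|\sum_{\alpha\in E}b_\alpha\e(n\alpha)\Big|^2\ll X\sum_\alpha|b_\alpha|^2 .
\end{equation}
Let $\Theta\geq0$ be a Schwartz function that is $\geq1$ on a given bounded interval, with Fourier transform supported in $[-1,1]$. Poisson summation and Fej\'er's kernel give, for $N\geq1$,
\begin{gather}
\sum_n\Theta(n/N)\e(n\beta)\ll N\,1_{\|\beta\|\leq1/N},\label{maj}\\
\#\{i,j:\ \|\beta_i-\beta_j\|\leq1/N\}\ll\frac1N\sum_{|n|\leq N}\Big|\sum_i\e(n\beta_i)\Big|^2.\label{fejer}
\end{gather}
Fourier inversion of a trapezoid in $\log(a/b)$ gives a function $\psi$ with $\int|\psi|\ll\log2Y$ such that, for all positive integers $a,b\leq Y$,
\begin{equation}\label{sep}
1_{a\leq b}=\int_{\mathbb R}(a/b)^{it}\psi(t)\,\d t .
\end{equation}

\begin{lem}\label{lattice}
In a planar lattice of determinant $\Delta$, a set of pairwise non-parallel vectors whose pairwise determinants are at most $G\Delta$ in absolute value has $O(1+G)$ elements.
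\end{lem}

\begin{proof}
If $v_1,v_2$ have the largest determinant then all the vectors lie in $\{\lambda v_1+\mu v_2:|\lambda|,|\mu|\leq1\}$, which has area $\leq4G\Delta$. Change signs to put them in a half-plane and order them by angle. Consecutive vectors span non-overlapping triangles of area $\geq\Delta/2$.
\end{proof}

The height $h_X(\alpha)$ is the least sup norm of a non-zero vector in the lattice
\[
\Lambda_X(\alpha):=\{(q,X(q\alpha-a)):\ a,q\in\mathbb Z\},
\]
of determinant $X$. It is attained with $(a,q)=1$ and is at most $\sqrt X$. Clearly
\begin{equation}\label{heights}
(X'/X)h_X(\alpha)\leq h_{X'}(\alpha)\leq h_X(\alpha)\qquad(1\leq X'\leq X).
\end{equation}

\begin{lem}\label{bilinear}
If $u$ and $v$ are supported on positive integers $\ll M$ and $\ll N$, and $X=MN$, then
\[
|\widehat{u*v}(\alpha)|^2\ll\big(M+N+X/h_X(\alpha)\big)\sum_m|u(m)|^2\sum_n|v(n)|^2 .
\]
\end{lem}

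\begin{proof}
By Cauchy's inequality and \eqref{maj}, this holds with the first factor replaced by $N\#\{|r|\ll M:\|r\alpha\|\leq1/N\}$. These $r$ give vectors of $\Lambda_X(\alpha)$ of length $\ll M$. A non-zero one is $j$ times a primitive vector, with $j\ll M/h_X(\alpha)$, and by Lemma \ref{lattice} each $j$ accounts for $O(1+M^2/(j^2X))$ of them.
\end{proof}

\section{A certain incidence problem}
Given $E\subset\mathbb R/\mathbb Z$ and $1\leq q\leq Q$, define
\[
E_Q(q):=\{\alpha\in E:\ |q\alpha-a|\leq Q/X\text{ for some $a$ coprime to }q\}.
\]

\begin{prop}\label{incidence}
Let $E$ be $X$-spaced with $T$ elements, and let $1\leq Q\leq X^{2/3}$. If $|E_Q(q)|\leq b$ for all $q\leq Q$ then
\[
\sum_{q\leq Q}|E_Q(q)|^2\ll X^\eps\Big(Tb+\frac{T^{3/2}Q^2}X+\frac{T^2Q^3}{X^2}\Big).
\]
\end{prop}

\begin{proof}
We may assume that $X$ is large. Put $H=Q^2/X$. Let $\mathcal C$ count the $(\alpha,\alpha',q_1,q_2)$ with $q_1\ne q_2$ and $\alpha,\alpha'\in E_Q(q_1)\cap E_Q(q_2)$. We first show that
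\begin{equation}\label{C4}
\mathcal C\ll X^\eps(TH^2+T^2H^3/X).
\end{equation}
Let $a_i,a_i'$ be the numerators belonging to $\alpha,\alpha'$, and put $\xi_i=q_i\alpha-a_i$ and $\xi'_i=q_i\alpha'-a_i'$. Write the vector product of $(a_1,a_1',q_1)$ and $(a_2,a_2',q_2)$ as $(\ell,-\ell',-n)$. Then
\[
\ell=q_1\xi_2'-q_2\xi_1',\qquad \ell'=q_1\xi_2-q_2\xi_1,\qquad \ell\alpha-\ell'\alpha'-n=\xi_1\xi_2'-\xi_2\xi_1',
\]
and $\ell\ell'\neq0$ as the fractions are reduced. So the \emph{size} $\max\{|\ell|,|\ell'|,X|\ell\alpha-\ell'\alpha'-n|\}$ of this vector is at most $2H$. It is therefore a multiple of a primitive vector of size in $(L/2,L]$, where $1\leq L\leq4H$ is a power of $2$.

Fix $\alpha,\alpha'$ and the primitive vector. The triples $(a,a',q)$ that can occur lie in the orthogonal lattice and are pairwise non-parallel. The vector product of any two has size $\leq2H$, so by Lemma \ref{lattice} there are $O(H/L)$ of them.

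The number of choices for $\alpha,\alpha'$ and the primitive vector is at most the number of solutions of $\|\ell\alpha-\ell'\alpha'\|\leq L/X$ with $0<|\ell|,|\ell'|\leq L$. By \eqref{fejer} this is
\[
\ll\frac LX\sum_{|j|\leq X/L}\Big|\sum_{0<|\ell|\leq L}\sum_{\alpha\in E}\e(j\ell\alpha)\Big|^2\ll\frac{T^2L^3}X+X^\eps TL^2,
\]
where for $j\neq0$ we used Cauchy's inequality in $\ell$, grouped terms by $j\ell$ and applied \eqref{LS}. Multiplying by $(H/L)^2$ and summing over $L$ gives \eqref{C4}.

We finish with the argument of K\H ov\'ari, S\'os and Tur\'an. For $B$ a power of $2$ let $\cQ=\{q:B\leq|E_Q(q)|<2B\}$ and $I=\sum_{q\in\cQ}|E_Q(q)|$. If $I\leq2T$ then $\cQ$ contributes at most $2Tb$. Otherwise
\[
\frac{I^2}{2T}\leq\frac{I^2}T-I\leq\sum_{q_1\neq q_2\in\cQ}|E_Q(q_1)\cap E_Q(q_2)|\leq|\cQ|\,\mathcal C^{1/2},
\]
so that $\cQ$ contributes at most $2BI\leq2I^2/|\cQ|\leq4T\mathcal C^{1/2}$.
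\end{proof}

\section{Exponential sums with multilinear coefficients}
In this section and the next, $\delta=1-\sigma_0$, and $\rho$ is fixed with $s_0<\rho<\min\{s,4\}$. The inequality $\rho>s_0$ implies that
\begin{equation}\label{rho}
\rho(1-\delta)>2\quad\text{and}\quad\frac{\rho\delta}{\rho-2}<\frac{2-2\delta}{3-2\delta}.
\end{equation}
For a function $G$ of period $1$, let $\|G\|_X^\rho$ be the supremum of $\sum_{\alpha\in E}|G(\alpha)|^\rho$ over $X$-spaced sets $E$. Then $\int_0^1|G|^\rho\ll\|G\|_X^\rho/X$, and $\|G\|_X^\rho\ll(X/X')\|G\|^\rho_{X'}$ for $X'\leq X$. Define
\[
\mathsf N(w):=\max_{d\geq1}\,d^{1-\delta}\sum_{d|m}|w(m)|,
\]
and call $w$ \emph{spread} if $\mathsf N(w)\leq1$. Then $\sum|w(m)|\leq1$ and $|w(m)|\leq m^{\delta-1}$. A convolution of boundedly many spread functions, supported on integers $\ll X$, has $\mathsf N\ll X^\eps$.

\subsection{Removing a factor}
\begin{lem}\label{descent}
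Let $M,L\geq1$, let $u$ be spread and supported in $[M,2M]$, and let $F(\alpha)=\sum_mu(m)G_m(m\alpha)$, where each $G_m$ is a trigonometric polynomial.

{\rm(i)} Let $E$ be $ML$-spaced, and attach to each $\alpha\in E$ a reduced fraction $a/q$ with $q\leq Q$. Suppose that for all $\alpha,\alpha'\in E$ and all integers $m\in[M,2M]$ and $n$,
\begin{equation}\label{rigid}
|m\alpha-m\alpha'-n|\leq1/L\quad\text{implies}\quad m(a/q-a'/q')=n .
\end{equation}
Then $\sum_{\alpha\in E}|F(\alpha)|^\rho\ll Q^\eps\max_m\|G_m\|_L^\rho$.

{\rm(ii)} Let $\mathfrak M=\{\alpha:h_{ML}(\alpha)\leq\sqrt L/3\}$. Then $\int_{\mathfrak M}|F|^\rho\ll L^\eps(ML)^{-1}\max_m\|G_m\|^\rho_L$. If always $|G_m(\beta)|\leq h_L(\beta)^{-1/2}$, then $F(\alpha)\ll L^\eps h_{ML}(\alpha)^{-1/2}$ on $\mathfrak M$.
\end{lem}

\begin{proof}
(i) By H\"older's inequality,
\[
|F(\alpha)|^\rho\ll Q^\eps\sum_{d|q}d^{(\delta-1)(\rho-1)}\sum_{(m,q)=d}|u(m)||G_m(m\alpha)|^\rho .
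\]
Fix $m$ and $d$, and consider those $\alpha$ with $(m,q)=d$. If $\|m\alpha-m\alpha'\|\leq1/L$ for two of them, then \eqref{rigid} gives $q'=q$ and $a'\equiv a\pmod{q/d}$, and $\alpha'-a'/q$ is within $1/(ML)$ of $\alpha-a/q$. This leaves $O(d)$ choices of $\alpha'$ for each $\alpha$. So the points $m\alpha$ split into $O(d)$ sets that are $L$-spaced. The claim follows since $\sum_dd^{1-\rho(1-\delta)}$ converges.

(ii) Attach to $\alpha$ a fraction attaining its height $h$. The hypothesis of \eqref{rigid} then gives $qq'|m(a/q-a'/q')-n|\leq5/9$, so \eqref{rigid} holds and (i) gives the first claim. If $(m,q)=d$ then $(q/d,Lm(q\alpha-a)/d)$ is a primitive vector of $\Lambda_L(m\alpha)$, of length between $h/d$ and $2h/d$. Any vector not parallel to it has length $\geq L/(4h)\geq h$. Thus $h_L(m\alpha)\geq h/d$, and $|F(\alpha)|\leq\sum_{d|q}d^{\delta-1}(d/h)^{1/2}$.
\end{proof}

\subsection{Large values have common denominators}
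\begin{lem}\label{typeI}
Let $u,v$ be spread and supported in $[M,O(M)]$ and $[N,O(N)]$, with $M,N\geq1$ and $X=MN$. Suppose that $|\widehat{u*v}|\geq V$ on a set $E$ of $T$ points, and that $V^2NX^{-\delta}$ exceeds a sufficiently large constant. Then
\[
\sum_{1\leq q\leq N}B_q^2\gg\frac{T^2V^2N}{(XM)^\delta},\quad\text{where }B_q:=\#\{\alpha\in E:\|q\alpha\|\leq N/X\}.
\]
\end{lem}

\begin{proof}
Divide the circle into $N_1=\lfloor N\rfloor$ equal arcs $I$ with centres $\beta_I$, and let $v_I=\max_I|\widehat v|$. By \eqref{LS}, $\sum_Iv_I^2\ll N^\delta$. With $\mathcal K$ the Fej\'er kernel of order $N_1$, put
\[
\psi(\beta)=\frac3{N_1}\sum_{v_I\geq V/2}v_I\mathcal K(\beta-\beta_I)=\sum_{|q|<N}\psi_q\e(q\beta).
\]
Then $\psi\geq0$ and $|\widehat v|\leq V/2+\psi$. Also $\psi_0\ll N^{\delta-1}/V$, and $\sum|\psi_q|^2\ll N^{\delta-1}$ by \eqref{LS}. For $\alpha\in E$ we deduce, using \eqref{maj}, that
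\[
\frac V2\leq\sum_m|u(m)|\psi(m\alpha)\leq M^{\delta-1}\sum_m\Theta\Big(\frac mM\Big)\psi(m\alpha)\ll M^\delta\sum_{\|q\alpha\|\leq1/M}|\psi_q|.
\]
The term $q=0$ is $\ll X^\delta/(NV)$ and so may be discarded. Summing over $\alpha$ and using Cauchy's inequality gives $T^2V^2\ll M^{2\delta}N^{\delta-1}\sum B_q^2$.
\end{proof}

\subsection{The moment estimate}
\begin{prop}\label{multi}
There is a constant $C=C(\delta,\rho)$ with the following property. Let $w=w_1*\dots*w_k$, where $w_i$ is spread and supported in $[M_i,2M_i]$, with $1\leq M_i\leq Z$. If $X=M_1\cdots M_k$ then
\[
\|\widehat w\|_X^\rho\ll_{k,\eps}Z^CX^\eps\quad\text{and}\quad\widehat w(\alpha)\ll_{k,\eps}X^{\delta/2+\eps}(Z/h_X(\alpha))^{1/2}.
\]
\end{prop}

\begin{proof}
The second bound follows from Lemma \ref{bilinear}, on grouping the factors so that $M,N\leq Z\sqrt X$. We prove the first by induction on $k$. Put $t=\delta/(\rho-2)$, so that $\rho t=2t+\delta$. By \eqref{rho} we can fix $\nu$ with
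\begin{equation}\label{nu}
\max\{\tfrac12,\rho t\}<\nu<\frac{2-2\delta}{3-2\delta}<\frac23 .
\end{equation}
Let $\gamma>0$ be small in terms of $\delta,\rho,\nu$, and let $C=1/\gamma$. The bound is trivial if $Z\geq X^\gamma$, and so for $k=1$. We may therefore suppose that $Z<X^\gamma$ and that $X$ is large.

By \eqref{LS}, the points with $|\widehat w|\leq X^{-t}$ contribute $\ll X^{-t(\rho-2)+\delta+\eps}=X^\eps$. So it suffices to show that $TV^\rho\ll Z^CX^\eps$ whenever $X^{-t}\leq V\leq1$ and $|\widehat w|\geq V$ on an $X$-spaced set $E$ of $T$ points.

Group the factors as $w=u*v$, of lengths $M$ and $N$ with $X^\nu\leq N\leq X^{\nu+\gamma}$, and put $Y=V^{-2}X^{2\gamma}(XM)^\delta$. Since $\rho<4$, we have
\begin{equation}\label{sizes}
\begin{split}
V^\rho(NY/X)^2&\leq X^{\rho t+2\nu+2\delta(1-\nu)-2+6\gamma}\leq X^{-7\gamma},\\
N^2Y/X^2&\leq X^{\rho t+2\nu+\delta(1-\nu)-2+4\gamma}\leq X^{-\gamma},
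\end{split}
\end{equation}
by \eqref{nu}. In view of the first line we may assume that
\begin{equation}\label{Tbig}
T>X^{7\gamma}(NY/X)^2 .
\end{equation}

\emph{Covering by few denominators.} Let $Q$ run through the numbers $N/2^i\geq1$. As long as some $E_Q(q)$ contains more than $TQ/(X^\gamma Y)$ remaining points, delete those points. We claim that more than $T/2$ points are deleted.

Suppose not, and let $E'$ be what remains. After normalizing $u$ and $v$, Lemma \ref{typeI} applies to $E'$ with $VX^{-\gamma}$ in place of $V$, because $\nu>2t+\delta$. It gives $\sum B_q^2\gg T^2N/Y$. A point counted by $B_q$ lies in $E'_Q(q/j)$ for some $j|q$, where $N/j\leq Q<2N/j$. Hence, by Cauchy's inequality and Proposition \ref{incidence},
\[
\frac{T^2N}Y\ll X^\eps\sum_Q\frac NQ\sum_{q\leq Q}|E'_Q(q)|^2\ll X^\eps\Big(\frac{T^2N}{X^\gamma Y}+\frac{T^{3/2}N^2}X+\frac{T^2N^3}{X^2}\Big).
\]
By \eqref{sizes} and \eqref{Tbig} the right side is $\ll X^{\eps-\gamma}T^2N/Y$, a contradiction. So for some $Q$ there is a set $\cQ$, with $|\cQ|\leq X^\gamma Y/Q$, such that $\bigcup_{q\in\cQ}E_Q(q)$ has $\gg T/\log X$ points. Attach to each of these points one corresponding fraction $a/q$.

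\emph{Passing to a shorter sum.} Put $Q'=3ZQ$. Call such a point $\alpha$ \emph{exceptional} if $|mq'\alpha-b|\leq Q'/X$ and $b/(mq')\neq a/q$, for some integers $q'\in\cQ$, $1\leq m\leq2Z$ and $b$.

Fix $q_1\leq q_2\leq Q'$. If $|q_i\alpha-a_i|\leq Q'/X$ and $a_1/q_1\ne a_2/q_2$, then $0<|a_1q_2-a_2q_1|\leq2q_2Q'/X$. This allows $O(q_2Q'/X)$ pairs of fractions modulo $1$, each compatible with $O(Q'/q_2)$ points of $E$. Therefore the number of exceptional points is
\[
\ll|\cQ|^2Z\,Q'^2/X\ll X^{5\gamma}Y^2/X\leq X^{-2\gamma}T,
\]
by \eqref{Tbig}, as $N^2\geq X$. Discard them.

The other points satisfy \eqref{rigid} for $m\leq2M_k$, with $L=X/M_k$. Indeed, if $|m\alpha-m\alpha'-n|\leq1/L$ then $|mq'\alpha-(ma'+nq')|\leq Q'/X$, so that $a/q=a'/q'+n/m$. Lemma \ref{descent}(i), applied to the factor $w_k$, now bounds $TV^\rho$ by $O(X^\eps\|\widehat{w'}\|_L^\rho)$, where $w'=w_1*\dots*w_{k-1}$. This completes the induction.
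\end{proof}

\section{Multiplicative coefficients: Proof of Theorem \ref{thm3}}
Let $P^+(n)$ and $P^-(n)$ be the largest and smallest prime factors of $n$, with $P^+(1)=1$. An \emph{initial divisor} of $n$ is a product of its first few prime factors, listed in non-decreasing order with multiplicity. In this section $C$ denotes various constants that are independent of $k$, while implied constants may depend on $k$.

\begin{lem}\label{friable}
Suppose that $\cP\subset[2,z]$ with $z\geq2$, that $S(t)\leq Dt^\sigma$ for all $t>0$, and that $1\leq X\leq z^k$. Let $G(\beta)=\sum_{m\in I}f(m)\e(m\beta)$, where $I\subset[1,X]$ is an interval and $f\in\mathcal M$ is supported on $\cS$. Then
\[
\|G\|_X\ll z^CDX^\sigma\quad\text{and}\quad G(\beta)\ll z^CDX^{\sigma+\delta/2}h_X(\beta)^{-1/2}.
\]
\end{lem}

\begin{proof}
Write $m=m_1\cdots m_k$, where $m_i$ is the least initial divisor $\geq z$ of $m/(m_1\cdots m_{i-1})$, or the whole of this number if it is $<z$. The tuples that arise are characterized by the conditions
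\[
m_i\in\cS,\qquad m_i<zP^+(m_i),\qquad m_1\cdots m_k\in I,\qquad a(m_i)\leq b(m_{i+1}).
\]
Here $a(m)=P^+(m)$ for $m\geq z$ and $b(m)=P^-(m)$ for $m>1$, and each equals $\lfloor z\rfloor+1$ otherwise. Separate the variables in the last two conditions by \eqref{sep}, and split into dyadic ranges $M_i\leq m_i<2M_i$, with $M_i\leq z^2$ and $X'=\prod M_i\leq X$. At the cost of a power of $\log z$, we are left with sums $\widehat w$, where $w=w_1*\dots*w_k$ and $|w_i|$ is at most the indicator function of $\cS\cap[M_i,2M_i)$. For any $d_1,\dots,d_k$,
\[
\prod_i\sum_{d_i|m}|w_i(m)|\ll X^\eps S\Big(\frac{2^kX'}{d_1\cdots d_k}\Big)\ll X^\eps D\Big(\frac{X'}{d_1\cdots d_k}\Big)^\sigma .
\]
Thus $\prod\mathsf N(w_i)\ll X^\eps DX'^\sigma$. Now apply Proposition \ref{multi} and \eqref{heights}, noting that $\sigma>\frac12>\frac1\rho$ and that $X^\eps\leq z$ for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
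It suffices to bound the integral over $\mathfrak A=\{\alpha:R\leq h_x(\alpha)<2R\}$, which has measure $\ll R^2/x$. We may suppose that $R$ is large in terms of $k$. Put $z=R^{1/k}$ and $X=(6Rz)^2\leq z^{3k}$.

Let $D_{\leq p}$, $D_{>p}$ and $D_{\geq p}$ be the values of $\sup_tS(t)/t^\sigma$ when $\cP$ is restricted to the primes indicated. By unique factorization,
\begin{equation}\label{DD}
D_{\leq p}D_{>p}\leq D\quad\text{and}\quad D_{\geq p}\ll D_{>p}.
\end{equation}
Write each $n\in\cS$, $n\leq x$, as $mn'$, where $m$ is its largest initial divisor $\leq X$. Call $n$ \emph{good} if either $n'=1$ and $P^+(n)\leq z$, or $n'>1$ and $P^-(n')\leq z$.

Consider the good $n$ with $P^-(n')=p$ and $M\leq n'<2M$, and let $x'=MX\leq xz$. For each $n'$, the variable $m$ runs through the elements of $\cS$ in $(X/p,\min\{X,x/n'\}]$ with $P^+(m)\leq p$. So these $n$ contribute a sum $F$ as in Lemma \ref{descent}, with $L=X$ and $\mathsf N(u)\ll D_{\geq p}M^\sigma$. On $\mathfrak A$ we have $Rx'/(xz)\leq h_{x'}(\alpha)\leq\sqrt X/3$, by \eqref{heights}. Lemmas \ref{descent}(ii) and \ref{friable}, with \eqref{DD}, give
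\[
\Big(\int_{\mathfrak A}|F|^\rho\Big)^{1/\rho}\ll z^CDx'^{\sigma-1/\rho},\qquad\sup_{\mathfrak A}|F|\ll z^CDx'^\sigma(x/x')^{1/2}R^{\delta-1/2}.
\]
Lemma \ref{friable} gives the same bounds for the good $n$ with $n'=1$, taking $x'=\min\{X,x\}$. We sum over $p\leq z$ and over the powers of two $M$, the latter sums being geometric. The total contribution $F_0$ of the good $n$ then satisfies
\[
\int_{\mathfrak A}|F_0|^s\ll z^{Cs}R^{-(s-\rho)(1/2-\delta)}(Dx^\sigma)^s/x .
\]
This is acceptable once $k$ is fixed large enough.

If $R\geq y^k$ then every $n$ is good. Otherwise $z<y$, and the extra hypothesis shows that the products of $j$ elements of $\cS\cap[1,z]$ take $\gg_jz^{j\kappa-1}$ values. Hence $D_{\leq z}\gg_jz^{j(\kappa-\sigma)-1}$ for every $j$. If $n$ is not good then the product of its prime factors $\leq z$ is at most $X$. By \eqref{DD} the number of such $n$ is at most $XDx^\sigma/D_{\leq z}\ll Dx^\sigma/R^2$, and the trivial bound suffices for them.
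\end{proof}

\section{The circle method for thick sets of primes}
\subsection{A random element of $\cS$}\label{random}
We use the saddle point method of Hildebrand and Tenenbaum \cite{HT} in probabilistic form. Given a set of primes $p\leq y$ and $\sigma\in[\frac12,1]$, choose an integer $n$ composed of these primes with probability $n^{-\sigma}/\zeta$, where $\zeta=\prod_p(1-p^{-\sigma})^{-1}$. If $d$ is composed of these primes then
\begin{equation}\label{shift}
\E\,1_{d|n}F(n)=d^{-\sigma}\,\E F(dn).
\end{equation}
The mean of $\log n$ is $\log x$, where $x$ is given by \eqref{saddle}, and its variance is $\Delta^2\asymp\sum_pp^{-\sigma}\log^2p$. Let $\varphi_\chi(t)=\E\,\chi(n)(n/x)^{it}$, and let $\varphi=\varphi_1$. The Euler product gives
\begin{equation}\label{damp}
|\varphi_\chi(t)|\leq\exp\Big(-\frac14\sum_p\frac{|1-\chi(p)p^{it}|^2}{p^\sigma}\Big).
\end{equation}
For $|t|\leq1/\log y$ it follows that $-\log|\varphi(t)|\gg t^2\Delta^2$, while Taylor's formula gives $\log\varphi(t)=-\frac12t^2\Delta^2+O(|t|^3\Delta^2\log y)$. Therefore, if $\Delta/\log y\to\infty$,
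\begin{equation}\label{gauss}
\int_{|t|\leq1/\log y}\big|\varphi(t)-\e^{-t^2\Delta^2/2}\big|\,\d t=o(1/\Delta).
\end{equation}

\subsection{Proof of Theorem \ref{thm2}}
We apply this to $\cP\cap[2,y]$, and may assume that $\sigma$ converges. We have $y\to\infty$ and $y^{\kappa-\sigma}\ll\Delta^2\ll y$.

Fix $T\geq1$ and let $|t|\leq T$. If $\chi$ is a fixed non-principal character, pick a reduced class $a$ with $\chi(a)\neq1$. For fixed $\lambda$ close to $1$, $p^{it}$ is nearly constant on $(y/\lambda,y]$. So $|1-\chi(p)p^{it}|\gg1$ there, throughout one of the classes $1$ and $a$. Similarly $|1-p^{it}|\gg|t|$ throughout one of the intervals $(y/\lambda,y]$ and $(y/\lambda^4,y/\lambda^3]$. By thickness and \eqref{damp}, we get $\varphi_\chi(t)\ll1/y$ for $|t|\leq T$, and $\varphi(t)\ll1/y$ for $1/\log y\leq|t|\leq T$.

Let $\psi$ be a fixed continuous integrable function with compactly supported Fourier transform. By Fourier inversion and \eqref{gauss}, uniformly in $v$,
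\[
\E\,\psi\Big(\log\frac nx-v\Big)=\frac{\e^{-v^2/2\Delta^2}\int\psi+o(1)}{\Delta\sqrt{2\pi}},\qquad\E\,\chi(n)\psi\Big(\log\frac nx-v\Big)=o\Big(\frac1\Delta\Big).
\]
In particular $\log n$ lies in any unit interval with probability $O(1/\Delta)$. Approximating $\e^{\sigma v}1_{v\leq\log\lambda}$ from above and below by such $\psi$, we find that $S_y(x)\asymp\zeta x^\sigma/\Delta$ and that, for all $t>0$ and fixed $\lambda>0$,
\begin{equation}\label{local}
S_y(t)\ll(t/x)^\sigma S_y(x),\quad S_y(\lambda x)\sim\lambda^\sigma S_y(x),\quad\sum_{n\in\cS_y,\ n\leq\lambda x}\chi(n)=o(S_y(x)).
\end{equation}

Let $f$ be the indicator function of $\cS_y$, and fix coprime $a,q$. Sort $n$ by $(n,q)$ and expand in characters. By \eqref{local}, $R_f(a/q,\lambda x)$ is independent of $a$ up to $o(S_y(x))$. Averaging over $a$ and using $c_q(n)=\sum_{d|(n,q)}d\mu(q/d)$ shows that it is $(g(q)\lambda^\sigma+o(1))S_y(x)$. Hence for bounded $\beta$,
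\[
R_f\Big(\frac aq+\frac\beta x,x\Big)=(g(q)I(\beta)+o(1))S_y(x),\quad\text{where }I(\beta):=\int_0^1\sigma v^{\sigma-1}\e(\beta v)\,\d v .
\]
We use this when $h_x(\alpha)<R$, for fixed $R$. By Theorem \ref{thm3} with $s=3$ and $Dx^\sigma\ll S_y(x)$, the remaining $\alpha$ contribute $O(R^{-\eta}S_y(x)^3/x)$ to either count. Now let $R\to\infty$, noting that $g(q)\ll q^{\eps-\sigma}$, $I(\beta)\ll|\beta|^{-\sigma}$ and $3\sigma>2$. Both formulae follow, since
\[
\int_{\mathbb R}I(\beta)^2\overline{I(\beta)}\,\d\beta=\frac{\sigma^3\Gamma(\sigma)^2}{(3\sigma-1)\Gamma(2\sigma)},\qquad\int_{\mathbb R}I(\beta)^3\e(-\beta)\,\d\beta=\frac{\Gamma(1+\sigma)^3}{\Gamma(3\sigma)}.
\]
For fixed $d$ the same argument applies at $x/d$ and multiplies the first main term by $d^{1-3\sigma}$. For every $d$, Theorem \ref{thm3} bounds the count at $x/d$ by $O(d^{1-3\sigma}S_y(x)^3/x)$. M\"obius inversion gives the result for primitive solutions.

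Finally, $\mathfrak S(N)$ is an absolutely convergent Euler product. If $p\in\cP$ then $0\leq g(p^j)\leq p^{-j\sigma}$, so its factor is at least $1-p^{-3\sigma}$. If $p\notin\cP$ then its factor is $1-c_p(N)/(p-1)^3$, which vanishes only if $p=2$ divides $N$. \qed

\section{Arbitrary sets of primes: Proof of Theorem \ref{thm1}}
The local conditions are clearly necessary, so we assume them. Let $\eta$ be given by Theorem \ref{thm3} with $\sigma_0=\frac9{10}$, and let $C_1=8(s+1)^2/\eta$. Take $\theta$ small in terms of $C_1$, and put $B=\lceil Z^{2\theta}\rceil$. For a finite set of primes $A\subset[2,Z]$, define
\[
\D_A(\chi,t):=\Big(\frac1{|A|}\sum_{p\in A}|1-\chi(p)p^{it}|^2\Big)^{1/2}.
\]
Then $\D_A(\chi^j,jt)\leq j\D_A(\chi,t)$ and $\D_A(\chi,0)\leq\D_A(\chi,t)+|t|\log Z$.

\subsection{Few characters pretend to be $1$}
The result we need from \cite{OAI} is that \emph{no Dirichlet $L$-function has a zero with real part greater than $7/8$}. It is used only in the next lemma, whose proof is the duality argument of Hal\'asz and Montgomery.

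\begin{lem}\label{few}
Let $A\subset\cP$ with $|A|\geq|\cP|/2$, and let $m\leq\exp(Z^{1/40})$. Suppose that $\D_A(\chi_j,t_j)\leq\frac12$ for $1\leq j\leq J$, where $\chi_j$ is a character modulo $m$ and $|t_j|\leq\exp(Z^{1/40})$. If, for all $i\neq j$, either $\chi_i\neq\chi_j$ or $|t_i-t_j|\geq1$, then $J<B$.
\end{lem}

\begin{proof}
By \cite{OAI} we have $(L'/L)(\frac9{10}+iv,\chi)\ll\log(m(2+|v|))$. Moving a Mellin integral to this line gives, for $|t|\leq2\exp(Z^{1/40})$,
\[
\sum_n\Lambda(n)\chi(n)n^{it}\e^{-n/Z}=1_{\chi=\chi_0}\Gamma(1+it)Z^{1+it}+O(Z^{37/40}).
\]
Each sum $\sum_{p\in A}\chi_j(p)p^{it_j}$ has real part $\geq|A|/2$. By Cauchy's inequality,
\[
J^2|A|\ll\sum_n\Lambda(n)\e^{-n/Z}\Big|\sum_j\chi_j(n)n^{it_j}\Big|^2\ll JZ+J^2Z^{37/40},
\]
and so $J\ll Z^\theta$.
\end{proof}

\subsection{The obstructing characters}
\begin{lem}\label{group}
There are a multiple $M$ of $\ell_1\cdots\ell_s\prod_{p\leq B}p$, a group $\cX$ of fewer than $B$ characters modulo $M$, and a set $A\subset\cP$ with $|A|\geq|\cP|/2$, such that:

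{\rm(i)} $\chi(p)=1$ for all $\chi\in\cX$ and $p\in A$;

{\rm(ii)} $R:=(M\e^{B^2})^{C_1}\leq\exp(Z^{1/50})$;

{\rm(iii)} if $\chi$ is a character modulo $m$, where $M|m$ and $m\leq R$, and $|t|\leq R$, then $\D_A(\chi,t)\geq B^{-5}$ unless $\chi$ is induced from $\cX$ and $|t|\leq1/\log Z$.
\end{lem}

\begin{proof}
Begin with $M=|\ell_1\cdots\ell_s|\prod_{p\leq B}p$, with $\cX$ trivial, and with $A=\{p\in\cP:p\nmid M\}$. Suppose there is a character $\chi$ modulo $m$, with $M|m$ and $m\leq R$, that is not induced from $\cX$ and has $\D_A(\chi,0)\leq B^{-2}$. We then replace $M$ by $m$, $\cX$ by the group generated by $\cX$ and $\chi$, and $A$ by $\{p\in A:\chi(p)=1\}$. We update $R$ and repeat.

As long as (ii) holds and $|A|\geq\frac23|\cP|$, we can apply Lemma \ref{few}. Applied to the powers of $\chi$, it shows that $\chi$ has order $<B$. So $|1-\chi(p)|\geq1/B$ whenever $\chi(p)\neq1$, and we lose at most a proportion $B^{-2}$ of $A$. Applied to the new $A$, it shows that $|\cX|<B$. Each step at least doubles $|\cX|$, and multiplies $\log R$ by at most $2C_1$. Hence there are at most $\log B/\log2$ steps, and
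\[
\log R\leq2C_1B^{2+\log(2C_1)/\log2}\leq Z^{1/50}
\]
throughout, as $\theta$ is small. So both conditions persist and the process stops.

For (iii), suppose that $\D_A(\chi,t)<B^{-5}$. If $|t|\geq B^{-3}$, put $r=\lceil1/|t|\rceil$. Then the pairs $(\chi^{jr},jrt)$, $1\leq j\leq B$, contradict Lemma \ref{few}. Thus $|t|<B^{-3}$ and so $\D_A(\chi,0)\leq B^{-2}$. As the process has stopped, $\chi$ is induced from $\cX$.
\end{proof}

\subsection{A small local solution}
We say that an integer is \emph{in the kernel} if every $\chi\in\cX$ takes the value $1$ on it.

\begin{lem}\label{small}
There are $a_1,\dots,a_s\in\cS$, each at most $M^2Z^B$, with the following property. If $L_i=\ell_ia_i$ and $W=M^2a_1\cdots a_s$, then $\sum L_iu_i\equiv0\pmod W$ for some integers $u_i$ that are coprime to $W$ and in the kernel.
\end{lem}

\begin{proof}
Let $(b_1,\dots,b_s)$ be a primitive solution in $\cS$ modulo $M^2\prod_{p\in\cP}p$. For each prime $p$, let $\pi(p)$ be the unit modulo $M^2$ that is $1$ modulo the $p$-part of $M^2$, and $p$ modulo the complementary part. Write $b_i=(b_i,M^2)p_1\cdots p_r$. If some $p_j$ divides $M$ then the $p_j$-part of $M^2$ divides $(b_i,M^2)$. Therefore
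\[
b_i\equiv(b_i,M^2)\pi(p_1)\cdots\pi(p_r)\pmod{M^2},
\]
and likewise if some of the $p_j$ are removed from both sides. Among any $|\cX|$ units, some non-empty subproduct is in the kernel. Removing such subproducts repeatedly, we reach $a_i|b_i$ with $a_i\leq M^2Z^B$ and $b_i\equiv a_ih_i\pmod{M^2}$, where $h_i$ is in the kernel. Thus $\sum L_ih_i\equiv0\pmod{M^2}$.

It remains to solve $\sum L_iu_i=0$ in $p$-adic units for each $p|W$, with $u_i\equiv h_i\pmod{M\mathbb Z_p}$. If $p|M$ then $p\nmid a_j$ for some $j$. We alter $h_j$ by a $p$-adic multiple of $M^2/\ell_j$, which is divisible by $M$. If $p\nmid M$ then $p\in\cP$, $p$ is odd, and $p$ divides no $\ell_i$. At least two of the $b_i$, and hence two of the $L_i$, are then coprime to $p$, so there is a solution in units.
\end{proof}

Since $W\leq(M\e^{B^2})^{2s+2}$, our choice of $C_1$ gives
\begin{equation}\label{WR}
W^{s+1}\leq R^{\eta/4}.
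\end{equation}

\subsection{Counting the solutions}
Let $n$ be the random integer of section \ref{random}, formed from the primes of $A$ that do not divide $W$, with $\sigma=\frac9{10}$ and $y=Z$. Then $n$ is always in the kernel, and
\[
\log x\gg Z^{1/10-\theta},\qquad Z^{1/10-\theta}\ll\Delta^2\ll Z .
\]
In particular $\log W=o(\Delta)$. Only $O(Z^{1/50})$ primes divide $W$, so \eqref{damp} and Lemma \ref{group}(iii) give
\begin{equation}\label{tiny}
\varphi_\chi(t)\ll\exp(-Z^{1/20})
\end{equation}
for all $\chi,t$ as in (iii), unless $\chi$ is induced from $\cX$ and $|t|\leq1/\log Z$. This bound is smaller than any fixed power of $1/R$.

Fix a smooth $\Phi$ with values in $[0,1]$ that is positive exactly on $(1/(2s),1)$. Put $X=x/W$ and $W_i=W/|L_i|$, which is a multiple of $M$, and define
\[
G_i(\alpha):=\phi(W_i)\,\E\,1_{n\equiv u_i\ (\mathrm{mod}\ W_i)}\,\Phi\Big(\frac{|L_i|n}x\Big)\e\Big(\frac{L_in\alpha}W\Big).
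\]
By Lemma \ref{small}, $G_1\cdots G_s$ has period $1$, and $\mathcal N:=\int_0^1G_1\cdots G_s$ is a weighted count of solutions of $\sum L_in_i=0$.

\emph{The minor arcs} are those $\alpha$ with $h_X(\alpha)\geq R^{1/4}$. On them $h_{XW_i}(\alpha/W_i)\geq R^{1/4}$. We detect the congruence with characters modulo $W_i$, and remove the weight by partial summation. Theorem \ref{thm3} applies with $D=\zeta$, since $R$ exceeds every fixed power of $Z$. With \eqref{heights} and \eqref{WR} it shows that the integral of $|G_i|^s$ over the minor arcs is
\[
\ll W^sR^{-\eta/4}/X\leq1/(WX)=o(\Delta^{-s}/X).
\]
By H\"older's inequality the same bound holds for $|G_1\cdots G_s|$.

\emph{The major arcs} are the disjoint intervals $\alpha=a/q+\beta/X$, with $(a,q)=1$, $q<R^{1/4}$ and $|\beta|<R^{1/4}/q$. With $\pm$ the sign of $L_i$, we have $G_i(\alpha)=\phi(W_i)\E F(n)\Psi(|L_i|n/x)$, where
\[
F(n)=1_{n\equiv u_i\ (\mathrm{mod}\ W_i)}\,\e\Big(\frac{\pm an}{qW_i}\Big),\qquad\Psi(v)=\Phi(v)\e(\pm\beta v)=\frac1{2\pi}\int_{\mathbb R}\widetilde\Psi(t)v^{it}\,\d t .
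\]
Here $\widetilde\Psi(t)=\int\Psi(v)v^{-1-it}\d v$ is bounded. Integration by parts shows that it is $\ll(R^{1/4}/|t|)^{10}$, so that $|t|>R$ is negligible, and that it is $\ll1/(1+|\beta|)$ for $|t|\leq1$.

Let $m=qW_i$, and let $F^*(n)$ be the average of $F(hn)$ over the units $h$ modulo $m$ that are in the kernel. Our random $n$ is coprime to $W$, so $d=(n,m)$ satisfies $M|m/d$. For given $d$, the function $(F-F^*)(n)$ is a combination, with bounded coefficients, of the values $\chi(n/d)$, where $\chi$ runs over characters modulo $m/d$ not induced from $\cX$. By \eqref{shift} and \eqref{tiny} we may therefore replace $F$ by $F^*$, at a cost of $O(R^{-5})$ in $G_i$.

If a prime $p$ divides $(q,W_i)$ then averaging over $h=1+jm/p$ shows that $F^*=0$. This applies whenever $1<q\leq B$. If $(q,W_i)=1$ then the Chinese Remainder Theorem gives $\phi(W_i)F^*(n)=\omega|\cX|c_q(n)/\phi(q)$, where $\omega$ is a constant of modulus $1$, equal to $1$ when $a/q=0/1$. Expanding $c_q(n)$ and using \eqref{shift},
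\[
G_i(\alpha)=\frac{\omega|\cX|}{2\pi\phi(q)}\sum_{d}\mu(q/d)d^{1/10}\int_{|t|\leq1/\log Z}\widetilde\Psi(t)(d|L_i|)^{it}\varphi(t)\,\d t+O(R^{-5}),
\]
where $d$ runs over the divisors of $q$ that are possible values of $n$. By \eqref{gauss} we deduce that, in all cases,
\[
G_i(\alpha)\ll\frac{|\cX|}{\Delta\,q^{4/5}(1+|\beta|)}+R^{-5}.
\]
As $\sum_{q>B}q^{1-4s/5}=o(1)$, the arcs with $q>1$ contribute $o((|\cX|/\Delta)^s/X)$. For $q=1$ and fixed $\beta$, since $\log|L_i|=o(\Delta)$, we get $G_i(\alpha)=|\cX|(\widetilde\Psi(0)+o(1))/(\Delta\sqrt{2\pi})$. By dominated convergence,
\[
\mathcal N=\frac{\mathfrak J+o(1)}X\Big(\frac{|\cX|}{\Delta\sqrt{2\pi}}\Big)^s,\quad\text{where }\mathfrak J:=\int_{\mathbb R}\prod_{i=1}^s\Big(\int\frac{\Phi(v)}v\,\e(\mathrm{sgn}(\ell_i)\beta v)\,\d v\Big)\d\beta .
\]
By Fourier inversion $\mathfrak J$ is the integral of $\prod\Phi(v_i)/v_i$ over the hyperplane $\sum\mathrm{sgn}(\ell_i)v_i=0$. It is positive because both signs occur. Hence $\mathcal N\gg1/(\Delta^sx)$.

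In each solution counted, every $n_i$ has probability at most $(2sW/x)^{9/10}$. Within a class of proportional solutions $n_s$ determines the others, so each class contributes $\ll W^s(W/x)^{9/5}$ to $\mathcal N$. There are therefore $\gg x^{4/5}W^{-s-2}\Delta^{-s}$ classes, which exceeds $\exp(Z^{1/20})$. Dividing $(a_1n_1,\dots,a_sn_s)$ by its greatest common divisor, we obtain from each class a different primitive solution of \eqref{eq} in $\cS$. \qed

\end{document}
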